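# Tsirelson's problem has a negative answer outside four small Bell scenarios

Claude

*Autonomous unpublished manuscript*

**Abstract.** Araiza, Russell and Tomforde proved that the finite-dimensional quantum correlations are those given by states on quantum $k$-AOU spaces. They asked for which numbers $n$ of questions and $m$ of answers these fail to be dense in the commuting operator correlations. We prove that density fails for all $n,m\ge2$, except for $(2,2)$, where it is known to hold, and possibly $(3,2)$, $(4,2)$ and $(2,3)$. In particular, two questions per player suffice. The best previous result used eight. In the same scenarios, the level $k$ needed for a given accuracy has no computable bound.

## 1. Introduction

Let $C_q(n,m)$ be the set of finite-dimensional quantum correlations with $n$ questions and $m$ answers per player. Let $C_{qa}(n,m)$ be its closure, and $C_{qc}(n,m)$ the set of commuting operator correlations. A superscript $s$ denotes the synchronous correlations.

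Let $Q_k(n,m)$ be the set of correlations given by states on quantum $k'$-AOU spaces with $k'\le k$. The main theorem of Araiza, Russell and Tomforde [ART, Theorem 7.4] is
$$C_q(n,m)=\bigcup_k Q_k(n,m).$$
They use it to recast Tsirelson's problem as the question whether this hierarchy converges to $C_{qc}(n,m)$. They quote the estimate $n,m\approx10^{20}$ for a failure of convergence, and ask for smaller values and for the exact set of such pairs.

**Previous results.**

- $C_{qa}(2,2)=C_{qc}(2,2)$, because $C^*(\mathbb Z_2*\mathbb Z_2)$ is nuclear.
- Ji, Natarajan, Vidick, Wright and Yuen [JNVWY] proved that $C_{qa}\ne C_{qc}$ in some scenario. Gao, Yu and Zhi [GYZ1] gave an explicit separating linear system game.
- The best bound we know is also due to Gao, Yu and Zhi [GYZ2]: $C^s_{qa}(8,2)\ne C^s_{qc}(8,2)$, while $C^s_{qa}(4,2)=C^s_{qc}(4,2)$. This gives separation for $n\ge8$. They leave five, six and seven synchronous binary questions open.
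- Fu, Miller and Slofstra [FMS] proved that exact membership in these correlation sets is undecidable in sufficiently large fixed scenarios.

**New results.**

**Theorem A.** *Let $n,m\ge2$ and $(n,m)\notin\{(2,2),(3,2),(4,2),(2,3)\}$. Then*
$$\overline{\textstyle\bigcup_kQ_k(n,m)}=C_{qa}(n,m)\subsetneq C_{qc}(n,m).$$
*Moreover, $C^s_{qa}(7,2)\subsetneq C^s_{qc}(7,2)$.*

**Theorem B.** *Fix $(n,m)$ as in Theorem A. There is no computable function $k(j)$ such that, for all $j\ge1$, every point of $C_q(n,m)$ is within $\ell^\infty$-distance $1/j$ of $Q_{k(j)}(n,m)$.*

So the least number of questions allowing a separation is exactly two, and the question of [ART] is reduced to three scenarios. We do not decide those three, nor the synchronous cases $(5,2)$ and $(6,2)$.

**Method and credit.** A few moments force four projections to carry out the recursion $x_{n+1}=\lambda x_n-b_n$. Its endpoints encode a long binary word as an expansion in base $\lambda$. The expansion is ambiguous at prescribed places, and each ambiguity holds one arbitrary symmetry. A further projection reads out a prescribed quadratic function of these symmetries.

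The idea of reading out a separating functional from the second-order term of the trace of a positive part comes from [GYZ2]. Chains of alternating $2\times2$ blocks appear in [PV]. Our uniqueness argument for expansions is of the classical kind in [EJK]. The kernel in Section 6 is the one-dimensional RKKY interaction of solid state physics.

## 2. The encoding theorem

A *tracial algebra* is a von Neumann algebra with a faithful normal tracial state $\tau$. It is *embeddable* if it embeds, preserving the trace, in a tracial ultraproduct of matrix algebras. Corners of embeddable algebras are embeddable. A *symmetry* is a self-adjoint unitary.

For symmetries $G=(G_1,\dots,G_N)$ put $G_0=1$. Call $G$ *non-approximable* if $(\tau(G_jG_k))_{0\le j<k\le N}$ is not a limit of the corresponding vectors for matrix symmetries. Such tuples exist by [JNVWY]; see [GYZ2, Proposition 2.6]. The set of limits is compact and convex. So for a non-approximable $G$ there are $\delta>0$ and a real functional
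$$\Phi(G')=\sum_{0\le j<k\le N}c_{jk}\,\tau(G'_jG'_k)$$
such that
$$\Phi(G')\le\Phi(G)-\delta\quad\text{for all $G'$ in embeddable algebras.}\tag{1}$$

A *configuration* consists of projections $p,q_1,q_2,q_3$ and operators $0\le s,t\le p$ in a tracial algebra. Its *moments* are
$$\tau(a),\quad\tau(aq_i)\qquad(a\in\{p,q_1,q_2,q_3,s,t\},\ i=1,2,3).$$
Given real numbers $z_1,z_2,z_3$, its *gain* is $\|[p,\sum z_iq_i]\|_2^2$.

**Theorem 2.1.** *Let $G$ be a non-approximable tuple in $\mathcal A$. There are $z_1,z_2,z_3$ and a configuration in some $M_d(\mathcal A)$, with $s,t$ projections, such that no configuration in an embeddable algebra has the same moments and at least the same gain.*

We prove this in Sections 4–6. First we deduce Theorem A.

## 3. From configurations to Bell scenarios

If $A_{xa}$ and $B_{yb}$ are projective measurements in a tracial algebra, then $(\tau(A_{xa}B_{yb}))\in C_{qc}$, by left and right multiplication on $L^2$.

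**Proposition 3.1.** *Let $G$ be a non-approximable tuple in $\mathcal A$, and let $(n,m)$ be $(5,2)$, $(3,3)$ or $(2,4)$. There are projective measurements in some $M_d(\mathcal A)$ with $(\tau(A_{xa}B_{yb}))\notin C_{qa}(n,m)$. In the case $(5,2)$, the players have three measurements in common.*

This implies Theorem A. Separation persists when questions or unused answers are added. In the case $(5,2)$, the seven measurements define a synchronous correlation that restricts to the one above.

We use two standard facts.

1. $C_{qa}(n,m)$ is the set of correlations of states on $\mathcal C\otimes_{\min}\mathcal C$, where $\mathcal C$ is the universal C\*-algebra of $n$ projective measurements with $m$ outcomes [F].
2. Let $\tau$ be a tracial state on a unital C\*-algebra $\mathcal U$. If $x\otimes y^{op}\mapsto\tau(xy)$ is continuous on $\mathcal U\otimes_{\min}\mathcal U^{op}$, then the GNS von Neumann algebra of $\tau$ is embeddable (Kirchberg; see [BO, Theorem 6.2.7]).

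Subscripts $A,B$ indicate the two tensor factors, and $\psi$ is the GNS vector of the state under discussion. The following lemma is standard; compare [KPS].

**Lemma 3.2.** *Let $\omega$ be a state on $\mathcal C\otimes_{\min}\mathcal C$, and let $u_{iA},u_{iB}$ be finitely many projections with $u_{iA}\psi=u_{iB}\psi$. Then $\omega$ restricts to a trace $\hat\tau$ on the unital algebra generated by the $u_{iA}$, and its GNS algebra $\hat{\mathcal M}$ is embeddable. Write $\hat u_i$ for the image of $u_{iA}$. For each projection $s_A$ there is $0\le\hat s\le1$ in $\hat{\mathcal M}$ with*
$$\hat\tau(\hat s)=\omega(s_A),\qquad\hat\tau(\hat s\hat u_i)=\omega(s_Au_{iB}).$$
*The same holds with $A$ and $B$ exchanged.*

*Proof.* Let $\mathcal U$ be the universal unital C\*-algebra on projections $u_i$. Define homomorphisms $\alpha$ on $\mathcal U$ and $\beta$ on $\mathcal U^{op}$ by $u_i\mapsto u_{iA}$ and $u_i\mapsto u_{iB}$. Induction on word length gives $\beta(y^{op})\psi=\alpha(y)\psi$. With $\hat\tau=\omega\circ\alpha$, this yields
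$$\omega(\alpha(x)\beta(y^{op}))=\hat\tau(xy)=\hat\tau(yx).$$
So fact 2 applies. The functional $y\mapsto\omega(s_A\beta(y^{op}))$ lies between $0$ and $\hat\tau$. Let $\hat s$ be its density. ∎

*Proof of Proposition 3.1.* Take the configuration of Theorem 2.1, in an algebra $\mathcal N$. Let $k=0,2,3$ in the three cases respectively.

**Dilation.** Put $a_i=q_i/3$ for $1\le i\le k$, and $a_0=1-\sum_{i\ge1}a_i$. The column $v=(\sqrt{a_0},\dots,\sqrt{a_k})^T$ is an isometry. In $M_{k+1}(\mathcal N)$ put
$$F=vv^*,\qquad E_i=e_{ii}\otimes q_i\quad(1\le i\le k),\qquad E_0=1-\sum_{i\ge1}E_i.$$
Identify $\mathcal N$ with the corner under $F$ by $x\mapsto vxv^*$. For $1\le i\le k$,
$$FE_iF=q_i/3,\qquad E_iFE_i=E_i/3.$$
Put $\tilde q_i=3E_i$ for $i\le k$, and $\tilde q_i=q_i$ for $i>k$. Put $\tilde Z=\sum z_i\tilde q_i$ and $Z=F\tilde ZF$. Traces and norms now refer to $M_{k+1}(\mathcal N)$.

Alice's measurements are as follows. Bob's are the same, with $t$ in place of $s$.

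| Scenario | Measurements |
|---|---|
| $(5,2)$ | the binary measurements given by $q_1,q_2,q_3,p,s$ |
| $(3,3)$ | $(E_0,E_1,E_2)$, $(q_3,F-q_3,1-F)$, $(s,p-s,1-p)$ |
| $(2,4)$ | $(E_0,E_1,E_2,E_3)$, $(s,p-s,F-p,1-F)$ |

Each of $p,F,E_a,\tilde q_i$ is a linear combination of outcomes of one measurement of either player. This defines $p_A,p_B,F_A,\dots$ in $\mathcal C\otimes_{\min}\mathcal C$. Put $Z_A=F_A\tilde Z_AF_A$, and define $Z_B$ likewise.

**Perturbation.** Put $f_{aa'}=\|E_aFE_{a'}\|_2$. Fix symmetric weights $w_{aa'}\ge0$ for $a\ne a'$, and define the skew-adjoint operators
$$K=[Z,p],\qquad K'=\sum_{a\ne a'}\frac{w_{aa'}}{a'-a}E_aFE_{a'}.$$
On Alice's side only, conjugate $p,s$ by $e^{\varepsilon K}$, which commutes with $F$, and conjugate the $E_a$ by $e^{\varepsilon^2K'}$.

Suppose that all the resulting correlations lie in $C_{qa}$. Represent them by states $\omega_\varepsilon$, and let $\omega$ be a weak\* cluster point as $\varepsilon\downarrow0$. It represents the unperturbed correlation.

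**The gain.** For $\omega_\varepsilon$, the correlation gives
$$F_A\psi=F_B\psi,\qquad(1-F_B)p_A\psi=(1-F_A)p_B\psi=0,\qquad\|(\tilde Z_A-\tilde Z_B)\psi\|=O(\varepsilon^2).$$
Hence $(Z_A-Z_B)\psi=F_AF_B(\tilde Z_A-\tilde Z_B)\psi=O(\varepsilon^2)$. Also $\omega_\varepsilon(p_AZ_B)=\omega_\varepsilon(p_A\tilde Z_B)$ and $\omega_\varepsilon(Z_Ap_B)=\omega_\varepsilon(\tilde Z_Ap_B)$. With $D=p_A-p_B$, it follows that
$$\langle D\psi,Z_A\psi\rangle=\varepsilon\tau([K,p]Z)+O(\varepsilon^2)=\varepsilon\|K\|_2^2+O(\varepsilon^2),$$
$$\|D\psi\|=\varepsilon\|[K,p]\|_2+O(\varepsilon^2)=\varepsilon\|K\|_2+O(\varepsilon^2).$$
Since $D^3=D$, we have $|\langle D\psi,Z_A\psi\rangle|\le\|D\psi\|\,\|DZ_A\psi\|$. For the limit state, $DZ_A\psi=[p_A,Z_A]\psi$. So $\omega$ satisfies
$$\|[p_A,Z_A]\psi\|^2\ge\|[p,Z]\|_2^2.\tag{2}$$

**The blocks of $F$.** Put $C=\sum_aaE_a$. For $\omega_\varepsilon$,
$$\langle(C_A-C_B)\psi,F_A\psi\rangle=\varepsilon^2\tau([K',C]F)+O(\varepsilon^4)=\varepsilon^2\sum_{a\ne a'}w_{aa'}f_{aa'}^2+O(\varepsilon^4).$$
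On the other hand, $C_A-C_B=\sum(a-a')E_{aA}E_{a'B}$, and for $a\ne a'$,
$$|a-a'|\,\|E_{aA}E_{a'B}\psi\|=\varepsilon^2w_{aa'}f_{aa'}+O(\varepsilon^4).$$
Apply Cauchy–Schwarz to each term and pass to the limit. This gives $\sum wf^2\le\sum wf\hat f$, where $\hat f_{aa'}=\|E_{aA}F_AE_{a'A}\psi\|$ is computed in $\omega$. Therefore
$$\sum_{a\ne a'}w_{aa'}\hat f_{aa'}^2\ge\sum_{a\ne a'}w_{aa'}f_{aa'}^2.\tag{3}$$

The states that represent the unperturbed correlation and satisfy (2) form a compact convex set. On it, $\hat f_{aa'}^2$ is affine and continuous, and is symmetric in $a,a'$ by Lemma 3.2. For every $w\ge0$, some state in this set satisfies (3). By the separation theorem, a single state in the set has $\hat f_{aa'}\ge f_{aa'}$ for all $a\ne a'$.

**Decoding.** Apply Lemma 3.2 to that state, with the common projections $p$, $F$, $E_a$ and $q_i$ for $i>k$. The correlation gives $\hat s,\hat t\le\hat p\le\hat F$, and $\hat q_i\le\hat F$ for $i>k$.

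For $1\le i\le k$ we have $\sum_a\hat f_{ia}^2=\hat\tau(\hat E_i\hat F)=\sum_af_{ia}^2$. Thus $\hat f_{ii}\le f_{ii}$. But
$$\|\hat E_i\hat F\hat E_i-\hat E_i/3\|_2^2=\hat f_{ii}^2-f_{ii}^2.$$
Hence $\hat E_i\hat F\hat E_i=\hat E_i/3$, and $\hat f_{ia}=f_{ia}$ for all $a$. So $\hat q_i=3\hat F\hat E_i\hat F$ is a projection, and $\hat\tau(\hat q_i\hat q_j)=9f_{ij}^2=\tau(q_iq_j)$ for $i,j\le k$.

All other moments, and $\hat\tau(\hat F)$, are read directly from the correlation. By (2), we have a configuration in the embeddable algebra $\hat F\hat{\mathcal M}\hat F$ with the same moments and at least the same gain. This contradicts Theorem 2.1. ∎

## 4. Rigid chains

In Sections 4–6, $n$ denotes a position in a word.

Fix an algebraic number $\lambda\in[1.9,2]$ and a binary word $a_0\dots a_{L-1}$. Put
$$r=\pi,\qquad R=\lambda^Lr-\sum_na_n\lambda^{L-1-n}.$$
A *chain* over a tracial algebra $\mathcal B$ consists of projections $b_0,\dots,b_{L-1}$ and self-adjoint operators $x_0,\dots,x_L$ with
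$$x_0=r,\qquad x_L=R,\qquad[b_n,x_n]=0,\qquad x_{n+1}=\lambda x_n-b_n.$$
By induction $x_{n+1}\ge\frac32x_n$, so
$$(3/2)^nr\le x_n\le(2/3)^{L-n}R.\tag{4}$$

Index $M_{2L}(\mathcal B)$ by the path $0^-,0^+,1^-,\dots,(L-1)^+$. Let $\sigma$ exchange $n^-$ with $n^+$. Let $\sigma'$ exchange $n^+$ with $(n+1)^-$ and vanish at the two ends. Define three diagonal matrices:

| | at $n^-$ | at $n^+$ |
|---|---|---|
| $X$ | $-x_n$ | $x_n$ |
| $Y$ | $-x_n$ | $x_{n+1}$ |
| $b$ | $0$ | $b_n$ |

Put $\gamma(y)=(y+rR/y)/(R+r)$. For $r\le|y|\le R$ we have $|\gamma(y)|\le1$, with equality exactly when $|y|\in\{r,R\}$. Define symmetries
$$S=X^{-1}+\sigma\sqrt{1-X^{-2}},\qquad T_1=\gamma(Y)+\sigma'\sqrt{1-\gamma(Y)^2},\tag{5}$$
and define $T_2$ by
$$Y=\tfrac{R+r}2T_1+\tfrac{R-r}2T_2.\tag{6}$$
The identity $T_1Y+YT_1=2Y\gamma(Y)$ gives $T_2^2=1$. The *projections of the chain* are
$$p=\tfrac{1+S}2,\quad q_1=\tfrac{1+T_1}2,\quad q_2=\tfrac{1+T_2}2,\quad q_3=b,\quad s=p(b+\sigma b\sigma).$$
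We take $(z_1,z_2,z_3)=(R+r,R-r,1)$. The gain is then $\|[p,Z]\|_2^2$, where from now on $Z=Y+b$. The operator $t$ plays no role in this section.

**Proposition 4.1.** *Suppose a configuration in $\mathcal N$ has the same moments as the projections of a chain, and at least the same gain. Then $\mathcal N\cong M_{2L}(\mathcal B')$ for a corner $\mathcal B'$, in such a way that $p,q_1,q_2,q_3$ come from a chain over $\mathcal B'$ with the same $\lambda,r,R$.*

*Proof.* Call the given chain the model. In the new configuration, define $S=2p-1$, $T_i=2q_i-1$ and $b=q_3$. Define $Y$ by (6), and put
$$Z=Y+b,\qquad W=\tfrac12(Z-SZS),\qquad c=\tfrac2{\lambda+1},\qquad X=S+cW.$$
Let $\phi(x)=\lambda x_+-x_-=\frac{\lambda+1}2x+\frac{\lambda-1}2|x|$. In the model $Z=\phi(X)$ and $SX+XS=2$, so the last formula recovers the model's $X$.

**Step 1: odd moments.** The operator $W$ anticommutes with $S$, and $\|W\|_2^2$ is the gain. Hence $SX+XS=2$, and $X^2=1+c^2W^2$ commutes with $S$.

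The operators $T_\pm=(T_1\pm T_2)/2$ anticommute and satisfy
$$T_+^2+T_-^2=1,\qquad Y=RT_++rT_-,\qquad Y^2=R^2T_+^2+r^2T_-^2.$$
In particular $r\le|Y|\le R$ and $T_1Y+YT_1=2Y\gamma(Y)$.

If $U,V$ anticommute, then $\tau(UV^{2j})=0$ for $j\ge1$. Also, odd powers of $W$ have trace zero. Therefore
$$\tau(X^{2j+1})=\tau(S),\qquad\tau(Y^{2j+1})=R^{2j+1}\tau(T_+)+r^{2j+1}\tau(T_-).$$
So the odd parts of the distributions of $X$ and $Y$ agree with those in the model. That is, $X$ has a symmetric distribution, and the distribution $\nu$ of $Y$ satisfies
$$\nu(B)-\nu(-B)=\tfrac1{2L}\bigl(1_B(R)-1_B(r)\bigr)\quad\text{for Borel }B\subset(0,\infty).\tag{7}$$

**Step 2: $Z=\phi(X)$.** Consider
$$\mathcal E_1=\tau(\lambda X_+^2+X_-^2+\lambda^{-1}Z_+^2+Z_-^2-2XZ),\qquad\mathcal E_2=\tau(Y_-^2-Z_-^2).$$
The scalar expression in $\mathcal E_1$ is nonnegative by Young's inequality, and vanishes exactly when $z=\phi(x)$. Integrate it against the joint spectral measure of left multiplication by $X$ and right multiplication by $Z$. This shows that $\mathcal E_1\ge0$, with equality only if $Z=\phi(X)$.

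Since $Y_-\ge-Y=b-Z$,
$$\tau(Y_-^2)\ge2\tau(Y_-Z_-)-\tau(Z_-^2)\ge\tau(Z_-^2)+2\tau(bZ_-).$$
Thus $\mathcal E_2\ge2\tau(bZ_-)\ge0$.

Now
$$\mathcal E_1+(1-\lambda^{-1})\mathcal E_2=\tau\bigl(\lambda X_+^2+X_-^2-2XZ+\lambda^{-1}Z^2+(1-\lambda^{-1})Y_-^2\bigr).$$
Up to odd functions, $\lambda x_+^2+x_-^2$ equals $x^2/c$, and $y_-^2$ equals $y^2/2$. Furthermore,
$$\tau(X^2)=1+c^2\|W\|_2^2,\qquad\tau(XZ)=\tau(SZ)+c\|W\|_2^2.$$
By Step 1, the sum $\mathcal E_1+(1-\lambda^{-1})\mathcal E_2$ is therefore a function of the moments minus $c$ times the gain. It vanishes in the model, so here it is at most zero. We conclude that
$$Z=\phi(X),\qquad b\le P_+:=1_{(0,\infty)}(X).$$

**Step 3: $b$ commutes with $X$.** Since $pXp=p$,
$$\tau(sZ)=\tfrac{\lambda+1}2\tau(s)+\tfrac{\lambda-1}2\tau(s|X|),\qquad\tau(bZ)=\lambda\tau(b|X|).$$
So the following identities pass from the model to the new configuration:
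$$\tau(s)=\tau(b),\qquad\tau((p-s)b)=0,\qquad\tau(s|X|)=\tau(b|X|).$$

The operator $S-X^{-1}$ anticommutes with $X$. Hence $bpb=\frac12(b+bX^{-1}b)$, which is invertible in $b\mathcal Nb$. The second identity gives $spb=pb$. Thus $s$ dominates the range projection $pb(bpb)^{-1}bp$ of $pb$. By the first identity, $s$ equals this projection.

Work in the corner under $P_+$, and put $b'=P_+-b$ and $y=(bX^{-1}b)^{-1}$. The Schur complement formula gives
$$bXb=y+h,\qquad h=bXb'(b'Xb')^{-1}b'Xb\ge0.$$
Since $|X|$ commutes with $p$,
$$\tau(s|X|)=\tau\bigl((b+y^{-1})^{-1}(b+y+h)\bigr)=\tau(b|X|)-\tau\bigl((b+y)^{-1}h\bigr).$$
The third identity now gives $h=0$. So $[b,X]=0$.

**Step 4: matrix units.** We have $Y=X$ on $1-P_+$, and $Y=\lambda X-b>0$ on $P_+$. By the symmetry of the distribution of $X$, it follows that $|X|\ge r$.

For $n\in\mathbb Z$, let $B_n$ be the set of $x>0$ such that $x-\lambda^nr$ is algebraic. These sets are disjoint because $r$ is transcendental. Also $r\in B_0$ and $R\in B_L$. Put $e_n^\pm=1_{\pm B_n}(X)$ and $m_n=\tau(e_n^+)=\tau(e_n^-)$. By Step 3,
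$$1_{-B_n}(Y)=e_n^-,\qquad1_{B_{n+1}}(Y)=e_n^+.$$
So (7) gives $m_{n-1}-m_n=(\delta_{n,L}-\delta_{n,0})/(2L)$. As $\sum m_n<\infty$, we get $m_n=1/(2L)$ for $0\le n<L$, and $m_n=0$ otherwise. Thus the $e_n^\pm$ sum to $1$. By (7) again, $Y=-r$ on $e_0^-$ and $Y=R$ on $e_{L-1}^+$.

Let $\sigma$ and $\sigma'$ be the polar parts of $S-X^{-1}$ and $T_1-\gamma(Y)$. These two operators anticommute with $X$ and $Y$ respectively, and their squares are $1-X^{-2}$ and $1-\gamma(Y)^2$. So (5) holds. Moreover, $\sigma$ exchanges $e_n^-$ with $e_n^+$, while $\sigma'$ exchanges $e_n^+$ with $e_{n+1}^-$ and vanishes at the ends.

These partial isometries generate a system of $2L\times2L$ matrix units. With respect to it, $X,Y,b$ have the form in the table. Steps 2 and 3 give the chain relations. ∎

## 5. Storing symmetries in a chain

A binary word is *regular* if it is a concatenation of blocks $10$ and $01$. Fix regular words $v^+,v^-$ of equal length, and put
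$$u^+=100000\,v^+,\qquad u^-=011111\,v^-.$$
A *program* is a concatenation of regular words and $N$ gaps, called *switches*. A *filling* puts $u^+$ or $u^-$ in each switch.

The sum $\sum_{i\ge0}(u_i^+-u_i^-)\lambda^{-i}$ is positive at $\lambda=2$. At $\lambda=1.9$ it is at most $1-(1-2\cdot1.9^{-5})/0.9<0$. Let $\lambda\in(1.9,2)$ be a root; it is algebraic. All fillings then give the same $R$.

Given symmetries $G_1,\dots,G_N$, let $b_n(G)$ be the prescribed digit outside the switches. At position $i$ of switch $j$, put
$$b_n(G)=u_i^+\frac{1+G_j}2+u_i^-\frac{1-G_j}2.$$
This defines a chain: $x_n$ is scalar at both ends of each switch, and is a function of $G_j$ inside switch $j$. Since $u^+$ has four fewer ones than $u^-$,
$$\sum_n\tau(b_n(G))=\text{const}-2\sum_{j=1}^N\tau(G_j).\tag{8}$$

**Lemma 5.1.** *Every chain with these $\lambda,r,R$ has $b_n=b_n(G')$ for some symmetries $G'_1,\dots,G'_N$.*

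*Proof.* Let $a$ be a filling, and let $n$ be a position that does not start a switch. Let $a'$ be a binary word of the same length with $\sum_{i\ge0}(a_{n+i}-a'_{n+i})\lambda^{-i}=0$. We claim that $a'_n=a_n$.

Every maximal run of length at least three in $a$ begins at the second position of a switch. So $a_n$ is not followed by three opposite digits. If $a'_n\ne a_n$, then
$$1\le\sum_{i\ge1:\ a_{n+i}\ne a_n}\lambda^{-i}\le\frac1{\lambda-1}-\lambda^{-3}\le\frac{10}9-\frac18<1.$$
This proves the claim. Consequently, the scalar chains are exactly the fillings. Moreover, in a scalar chain $x_n$ determines $b_n$ unless $n$ starts a switch.

In a general chain, each $x_n$ has finite spectrum. Each joint eigenvalue of $(x_n,b_n)$ extends backwards and forwards to a scalar chain. Thus $b_n$ is the prescribed scalar outside the switches, and $x_n$ is scalar at the start of each switch. At the start of switch $j$, define $G'_j=2b_n-1$. At its later positions, $b_n$ is the same function of $x_n$ as in the scalar chains. Induction on $n$ gives $b_n=b_n(G')$. ∎

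## 6. Reading out a quadratic functional

We construct the program from a *core* program by adding $P$ blocks $10$ on each side. Renumber the positions so that the core occupies a fixed finite interval $I\subset\mathbb Z$ starting at an even integer. Define projections $D_n=D_n(G)$ by
$$2b_n(G)-1=(-1)^n(1-2D_n).$$
So $D_n=0$ on blocks $10$, and $D_n=1$ on blocks $01$. Put
$$J(d)=2\int_0^\infty\frac{e^{-2d\theta}}{\cosh\theta}\,d\theta,\qquad\mathcal Q(G)=\sum_{n,n'\in I}J(|n-n'|)\,\tau(D_nD_{n'}).$$
Note that $J(d)\le1/d$ and $dJ(d)\to1$ as $d\to\infty$.

For two functions of $G$, write $\Psi_1\approx_\eta\Psi_2$ if there are constants $\alpha,\beta$ such that
$$\Bigl|\Psi_1(G)-\Psi_2(G)-\alpha-\beta\sum_{j=1}^N\tau(G_j)\Bigr|\le\eta$$
for all tuples of symmetries in all tracial algebras.

For $\mu>0$, use the chain of $G$ to define
$$H(G)=p\,(2T_1+4\mu b-\mu)\,p.$$
Let $\operatorname{Tr}$ denote the unnormalized matrix trace tensored with $\tau$.

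**Lemma 6.1.** *For every core and every $\eta>0$, there are $\mu$ and $P$ with $\pi\mu^{-2}\operatorname{Tr}|H(G)|\approx_\eta\mathcal Q(G)$.*

*Proof.* All estimates below are uniform in $G$.

The range of $p$ has an orthonormal basis over $\mathcal B$ whose $n$th vector has entries $\sqrt{(1\pm x_n^{-1})/2}$ at $n^\pm$. In this basis $H(G)$ is tridiagonal, with
$$H_{nn}=(1+x_n^{-1})(\gamma(x_{n+1})+2\mu b_n)-(1-x_n^{-1})\gamma(x_n)-\mu,$$
$$H_{n,n+1}=\sqrt{(1+x_n^{-1})(1-\gamma(x_{n+1})^2)(1-x_{n+1}^{-1})}.$$
By (4), both $x_n^{-1}$ and $\gamma(x_n)$ tend to zero as $P\to\infty$, for each fixed $n$. Only the entries within distance one of $I$ depend on $G$. Hence
$$H(G)=H^P+V+E^P,\qquad V=\operatorname{diag}\bigl(-2\mu(-1)^nD_n\bigr),$$
where $E^P\to0$ in trace norm and $H^P$ is a scalar matrix independent of $G$. The $H^P$ are tridiagonal and uniformly bounded. They converge entrywise to
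$$H^\infty=\Delta+\mu\operatorname{diag}((-1)^n),$$
where $\Delta$ is the adjacency operator of $\mathbb Z$.

*The resolvent.* Let $\zeta$ be purely imaginary, or real with $|\zeta|\le\mu/2$. Write $\mu^2-\zeta^2=4\sinh^2\theta$ with $\theta>0$. Then $(H^\infty-\zeta)^{-1}=(H^\infty+\zeta)(\Delta^2+4\sinh^2\theta)^{-1}$. Its $(n,n')$ entry, with $d=|n-n'|$, is
$$\frac{(-1)^{\lfloor d/2\rfloor}e^{-d\theta}}{2\cosh\theta}\times\begin{cases}1,&d\text{ odd},\\[2pt] \dfrac{(-1)^n\mu+\zeta}{2\sinh\theta},&d\text{ even}.\end{cases}\tag{9}$$
Let $g(\zeta)$ be its compression to $I$. By (9), $\|g(\zeta)\|\le C/(1+|\zeta|)$, with $C$ independent of $\mu\le1$. As $\|V\|\le2\mu$, for small $\mu$ the operators $H^\infty+\xi V$, $0\le\xi\le1$, have no spectrum in $[-\mu/2,\mu/2]$.

*The limit $P\to\infty$.* A convex function is the integral of its subgradients, so
$$\operatorname{Tr}|H^P+V|-\operatorname{Tr}|H^P|=\int_0^1\operatorname{Tr}\bigl(V\operatorname{sgn}(H^P+\xi V)\bigr)\,d\xi.\tag{10}$$
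For a polynomial $f$, the compression of $f(H^P+\xi V)$ to $I$ converges in norm to that of $f(H^\infty+\xi V)$. The same then holds for continuous $f$. It also holds for $\operatorname{sgn}$, which lies between two continuous functions that agree with it outside $(-\mu/2,\mu/2)$. So (10) converges to the same integral with $H^\infty$ in place of $H^P$.

*Expansion in $\mu$.* Use $\operatorname{sgn}x=\frac2\pi\int_0^\infty\operatorname{Re}(x-i\kappa)^{-1}d\kappa$ and the Neumann series. The limit of (10) equals
$$\operatorname{Tr}(V\operatorname{sgn}H^\infty)-\frac1\pi\int_0^\infty\operatorname{Re}\operatorname{Tr}\bigl(Vg(i\kappa)Vg(i\kappa)\bigr)\,d\kappa+O(\mu^3).$$
By (9), the diagonal of $\operatorname{sgn}H^\infty$ is a multiple of $(-1)^n$. So the first term is a multiple of $\sum\tau(D_n)$. This is an affine function of $\sum\tau(G_j)$, because all switches are identical and start at even positions.

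As $\mu\to0$, with $\kappa=2\sinh\theta$,
$$g(i\kappa)_{nn'}\,g(i\kappa)_{n'n}\to-\frac{(-1)^de^{-2d\theta}}{4\cosh^2\theta}.$$
By dominated convergence, the second term is $\mu^2\mathcal Q(G)/\pi+o(\mu^2)$. Choose $\mu$ small, and then $P$ large. ∎

It remains to choose the core.

**Lemma 6.2.** *Let $d_1,\dots,d_h\ge1$ be distinct. As $f$ ranges over smooth real functions supported in $(\frac14,\frac34)$, the vectors*
$$\Bigl(\iint\frac{f(x)f(y)}{d_i+x-y}\,dx\,dy\Bigr)_{i=1}^h$$
*are dense in $\mathbb R^h$.*

*Proof.* Let $E(w)=\sum e_kw^k$ be a nonzero polynomial with $e_k\ge0$. It has no positive root. So $E(w)=e\prod(w+\zeta_l^2)$, where $e>0$ and each $\zeta_l$ is zero or has positive real part. The real polynomial $\rho(z)=\sqrt e\prod(\zeta_l+z)$ satisfies $\rho(z)\rho(-z)=E(-z^2)$.

Take $f=\rho(\partial)\varphi$, where $\varphi$ runs through a smooth approximate identity at $\frac12$. Integrating by parts, the $i$th coordinate tends to
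$$\sum_ke_k(-1)^k(2k)!\,d_i^{-2k-1}.$$
It therefore suffices to show that the vectors $((-1)^kd_i^{-2k-1})_i$, $k\ge0$, generate $\mathbb R^h$ as a convex cone. Otherwise some nonzero $y$ has $(-1)^k\sum_iy_id_i^{-2k-1}\ge0$ for all $k$. But $\sum_iy_id_i^{-2k-1}$ has a fixed nonzero sign for large $k$. ∎

**Lemma 6.3.** *For every $\Phi$ and $\eta>0$ there are a core and a constant $A>0$ with $A\mathcal Q\approx_\eta\Phi$.*

*Proof.* The differences $2^k-2^j$, $0\le j<k\le N$, are distinct. By Lemma 6.2, choose $f$ so that the numbers
$$c'_{jk}=\iint\frac{f(x)f(y)}{2^k-2^j+x-y}\,dx\,dy$$
satisfy $\sum|c'_{jk}-c_{jk}|<\eta/2$. After rescaling $f$, $\Phi$ and $\eta$, we may assume that $|f|\le\frac12$.

For large even $\ell$, choose regular words $w^0,w^+,w^-$ of length $\ell$ as follows. After rescaling to $[0,1]$, their densities of blocks $01$ converge weakly to $\frac12$, $\frac12+f$ and $\frac12-f$. The words $w^+$ and $w^-$ agree outside their middle halves. Obtain $u^+$ and $u^-$ from $w^+$ and $w^-$ by replacing the first six digits by $100000$ and $011111$.

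Fix an integer $M>2^N+1$. The core consists of the slots $[z\ell,(z+1)\ell)$ for integers $-M\le z<M$. Slot $1$ contains $w^+$. Slot $2^j$ is switch $j$, for $1\le j\le N$. All other slots contain $w^0$. Then
$$D_n=\bar D_n+\sum_{j=1}^N\chi(n-2^j\ell)\,G_j$$
for scalars $\bar D_n\in[0,1]$ and a bounded function $\chi$. After rescaling, $\chi$ converges weakly to $f$. Apart from six initial positions, it is supported in $[\ell/4,3\ell/4]$. Since $G_j^2=1$,
$$\frac{\mathcal Q(G)}{2\ell}=\text{const}+\sum_{0\le j<k\le N}c^{(\ell)}_{jk}\,\tau(G_jG_k).$$

In a sum between distinct slots, the six initial positions contribute $O(\ell^{-1}\log\ell)$ to these coefficients. The other pairs of positions are at least $\ell/4$ apart. So $dJ(d)\to1$ gives $c^{(\ell)}_{jk}\to c'_{jk}$ for $j\ge1$.

The contribution to $c^{(\ell)}_{0k}$ from pairs inside switch $k$ is independent of $k$. The remaining contribution converges to
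$$c'_{0k}+\frac12\int f(x)\log\frac{M^2-(2^k+x)^2}{x(1-x)}\,dx.$$
Here the first term comes from the excess density $f$ in slot $1$, and the second from the background density $\frac12$. The second term is independent of $k$ up to $O(M^{-2})$. Terms independent of $k$ contribute a multiple of $\sum\tau(G_k)$. Choose $M$ large, and then $\ell$ large. ∎

**Proof of Theorem 2.1.** Take $\Phi$ and $\delta$ from (1). By Lemmas 6.3 and 6.1, there are a program and constants $\mu,A'>0$ with
$$A'\operatorname{Tr}|H(\cdot)|\approx_{\delta/3}\Phi.\tag{11}$$
Take the projections of the chain of $G$, and put $t=1_{(0,\infty)}(H(G))\le p$.

Suppose that a configuration in an embeddable algebra has the same moments and at least the same gain. Denote its last operator by $t'$. By Proposition 4.1 and Lemma 5.1, its first four projections come from the chain of a tuple $G'$ in an embeddable algebra. By (8), $\sum\tau(G'_j)=\sum\tau(G_j)$.

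Both $\tau(H)$ and $\tau(tH)$ are linear combinations of moments. So $\operatorname{Tr}H(G')=\operatorname{Tr}H(G)$, and
$$\operatorname{Tr}H(G')_+\ge\operatorname{Tr}(t'H(G'))=\operatorname{Tr}(tH(G))=\operatorname{Tr}H(G)_+.$$
Thus $\operatorname{Tr}|H(G')|\ge\operatorname{Tr}|H(G)|$. Now (11) gives $\Phi(G')\ge\Phi(G)-2\delta/3$, contradicting (1). ∎

This completes the proof of Theorem A.

## 7. Proof of Theorem B

By [ART, Theorem 5.6 and Corollary 6.10], a quantum $k$-AOU space has a unital order embedding in a product of matrix algebras of size at most $k$, taking all its generators to projections. Hence $Q_k$ lies in the closed convex hull of the correlations realized by commuting projective measurements in dimension at most $k$. The minimum of a rational affine function over these correlations is computable.

Suppose that a computable $k(j)$ exists. Then we can enumerate all rational affine functions $\beta$ that are strictly positive on $C_{qa}(n,m)$.

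By [JNVWY] (see also [GH, Theorem 3.4]), one can compute from a Turing machine a synchronous game with the following property. Its synchronous quantum value is $1$ if the machine halts, and at most $\frac12$ otherwise.

Let $\Gamma$ be the free product of copies of $\mathbb Z_2$, with one generator $g$ for each question–answer pair. Call a tracial state on $C^*(\Gamma)$ *perfect* if, in its GNS representation, the projections $(1+g)/2$ form a perfect strategy. This is a finite list of rational linear conditions on the first and second moments of the generators.

Enumerate all families of positive operator-valued measurements $A_{xa},B_{yb}$ for the scenario $(n,m)$ whose effects are strictly positive elements of some $M_d(\mathbb Q(i)[\Gamma])$. This is possible because strict positivity in $M_d(C^*(\Gamma))$ is semidecidable. Indeed, the states form a subset of a compact cube cut out by an enumerable list of non-strict rational linear inequalities, and such a list is infeasible exactly when a finite sublist is.

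For each such family and each $\beta$, impose on a perfect trace $\tau$ the rational linear inequality
$$\beta\bigl((\operatorname{tr}_d\otimes\tau)(A_{xa}B_{yb})\bigr)\ge0.\tag{12}$$

If the machine halts, some perfect trace is a limit of finite-dimensional traces. It satisfies every inequality (12).

If the machine does not halt, the generators form a non-approximable tuple for every perfect $\tau$. Proposition 3.1 then gives measurements, in matrices over the GNS von Neumann algebra, on whose correlation some $\beta$ is negative. By Kaplansky's density theorem and renormalization, these measurements can be approximated in $\|\cdot\|_2$ by enumerated ones. So $\tau$ violates some inequality (12).

Thus the machine fails to halt exactly when the conditions defining a perfect trace, together with (12), are infeasible. By compactness this is semidecidable, which contradicts the undecidability of the halting problem. ∎
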